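\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{oq}{Open Question}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ketbra}[2]{|#1\rangle\langle#2|}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\GapIP}{\mathrm{GapIP}}
\newcommand{\ZeroSum}{\mathrm{ZeroSum}}
\newcommand{\Q}{Q^{\parallel}}
\newcommand{\Rpub}{R^{\parallel,\mathrm{pub}}}

\begin{document}
\begin{titlepage}
\title{Fooling Coordinates: Quantum Messages Cannot Replace\\ a Public Coin for Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
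\maketitle
\begin{abstract}
We study simultaneous quantum messages. We obtain two lower bounds for players who share neither randomness nor entanglement:
\begin{enumerate}
\item A partial Boolean function of \emph{two} players, with inputs of $n\lceil\log n\rceil$ bits, has a classical public-coin protocol with $\lceil\log n\rceil$-bit messages, but requires $\Omega(\sqrt n)$ qubits.
\item A total Boolean function of $k$ players, with inputs of $n$ bits, has a classical public-coin protocol with $2$-bit messages, but requires messages of $\Omega(\min\{k,n\})$ qubits.
\end{enumerate}
The first bound answers a question of Gavinsky, Kempe, Regev and de~Wolf (STOC 2006). Exponential separations of this kind were known for relations and for three or more players. Our gap is the largest possible up to logarithmic factors, and it shows that the exponential overhead in Yao's simulation of public coins by quantum fingerprints is unavoidable. The case of a total function of two players remains open.
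\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

Alice and Bob each hold a list of $n$ short bit strings. Each may send one postcard to a referee, who wants to know whether most pairs of strings in matching positions are orthogonal, or most are not. If the two can consult the same table of random numbers, they pick a position together and write down what they have there. Suppose that they have no such table, but that postcards can carry qubits. Are short postcards still enough?

This is a question about the \emph{simultaneous message passing} model~\cite{Yao79}, in which shared randomness is a valuable resource. Testing equality of $N$-bit strings takes $O(1)$ bits with a public coin and $\Theta(\sqrt N)$ bits with private coins~\cite{Amb96,NS96,BK97}. Buhrman, Cleve, Watrous and de~Wolf~\cite{BCWW01} discovered that $O(\log N)$ qubits suffice with no shared resource at all. Yao~\cite{Yao03} then showed that every $c$-bit public-coin protocol for a Boolean function can be simulated with $2^{O(c)}\log N$ qubits. For $c=\Theta(\log N)$ this guarantee is empty, and it has been asked repeatedly whether the exponential is necessary~\cite{GKW04,GS05}. Gavinsky, Kempe, Regev and de~Wolf~\cite{GKRW06} separated the two models exponentially by a \emph{relation}, where many outputs are allowed, and asked whether a function can do the same.

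\begin{oq}\label{oq:main}
Is there a two-player Boolean function, possibly partial, that has a polylogarithmic classical protocol with a public coin, but no polylogarithmic quantum protocol without shared resources?
\end{oq}

Gavinsky, Ito and Wang~\cite{GIW13} found such a function for three or more players. To our knowledge, the original two-player question has remained open. We answer it positively, and the function is the one in the puzzle above.

\subsection{Prior lower bound techniques and their limits}

The usual lower bounds for quantum messages, such as the random access code bound~\cite{Nay99}, hold also when the players share randomness. They cannot resolve Open Question~\ref{oq:main}. A proof must exploit the players' inability to coordinate, and we are aware of three ways of doing so.

The first is \emph{derandomization}. Babai and Kimmel~\cite{BK97} replace a private-coin message by a deterministic one that is at most quadratically longer. A version of this survives when one of the two messages is quantum~\cite{GRW08}. It cannot survive when both are, because equality is then easy.

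The second is \emph{margin complexity}. Gavinsky, Kempe and de~Wolf~\cite{GKW06} use it to characterize protocols that repeatedly compare quantum fingerprints. This gives exponential lower bounds for that class of protocols, but does not cover a referee who performs an arbitrary measurement.

The third is to find a \emph{coordinate about which every message says little}. The relation of~\cite{GKRW06} forces the referee to name a coordinate and report both players' bits there. A direct product theorem for state identification then gives a bound of $\Omega(N^{1/3})$ qubits. A Boolean output names no coordinate, so one must instead control the combined effect of all of them. Here a simple calculation shows what is special about two players. A $b$-qubit message moves by about $\sqrt{b/n}$ in trace distance when a typical one of $n$ coordinates changes. With $k$ players, this suggests an advantage of $(b/n)^{k/2}$ per coordinate, and $n(b/n)^{k/2}$ in total. The total is small for $k\ge3$, the range covered by~\cite{GIW13}. For $k=2$ it equals $b$ and says nothing. This is no accident, since fingerprints do distinguish close strings from distant ones.

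\subsection{Our contribution}

We prove the following bounds on the number of qubits in a message.
\begin{enumerate}
\item Deciding whether $k$ vectors in $\F_2^n$, one per player, sum to zero requires $\Omega(\min\{k,n\})$ qubits. With a public coin, two bits suffice (Section~\ref{sec:many}).
\item The two-player gap inner product problem on $n$ strings of $m$ bits requires $\Omega(\min\{2^{m/2},\sqrt n\})$ qubits. With a public coin, $m$ bits suffice (Section~\ref{sec:two}).
\end{enumerate}
The second bound is our main result. Taking $m=\lceil\log n\rceil$ settles Open Question~\ref{oq:main}. The first bound concerns a total function, but needs many players.

Our argument resembles the \emph{fooling views} technique of Abboud, Censor-Hillel, Khoury and Lenzen~\cite{ACKL17}, developed for triangle detection under limited bandwidth. In their one-round bound, a node receives short messages from two neighbors and must decide whether these are adjacent. A counting argument shows that each message is blind to many potential edges, and an averaging argument finds an edge to which both are blind. In their multi-round bound, indistinguishability is kept as an invariant and restored after every step.

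Our proof has a similar shape, with information in place of counting. We start from independent inputs and look for a \emph{fooling coordinate}, about which both messages reveal only $O(b/n)$ bits given the coordinates handled so far. We plant the desired inner product there, and repeat. After $2n/3$ steps the value of the function is determined, and we must show that the referee has noticed nothing.

Unlike in~\cite{ACKL17}, the blindness is only approximate, so each step has a price. We need this price to be $o(1/n)$, while the calculation above gives $b/n$. There are two causes. A quantum message can hold a coordinate in superposition, with amplitude $\sqrt{b/n}$. In addition, the coordinates already planted correlate the two inputs, and the players might use them as a public coin. We show that both effects are damped by the normalized spectral norm $\lambda\approx2^{-m/2}$ of the inner product matrix. The price of a step drops to
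\[
O\left(\lambda\cdot\frac bn+\frac{b^2}{n^2}\right),
\]
where the second term corresponds to both players happening to send the same coordinate.

The main new step is Lemma~\ref{lem:product}, which deals with superpositions. It uses the following classical theorem to replace arbitrary messages by pure states close to a fixed vector. For those, the part of order $\sqrt{b/n}$ is a vector in a Hilbert space, and Parseval's identity applies to it. Below, $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ denotes the fidelity.

\begin{theorem}[Uhlmann; see~\cite{Wat18}]\label{thm:uhlmann}
Let $\rho$ and $\sigma$ be states on $\mathbb C^d$, and let $\ket\psi\in\mathbb C^d\otimes\mathbb C^d$ be a purification of $\sigma$. Then $\rho$ has a purification $\ket\phi\in\mathbb C^d\otimes\mathbb C^d$ with $\langle\psi|\phi\rangle=F(\rho,\sigma)$.
\end{theorem}

Appendix~\ref{app:noisy} shows that a polynomial lower bound persists if the players have unlimited noisy shared randomness, and each is entangled with the referee. Section~\ref{sec:discussion} lists the questions that we leave open.

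\subsection{Further related work}

\paragraph{Imperfect shared randomness.}
The gap inner product problem is due to Bavarian, Gavinsky and Ito~\cite{BGI14}. They proved lower bounds for \emph{classical} protocols whose players share noisy randomness, and related the ability to pick a common coordinate to hypercontractivity. Appendix~\ref{app:noisy} borrows that idea. Our coordinate-by-coordinate scheme is close in spirit to~\cite{GKRW06,GIW13,BGI14}, and we claim no novelty for the scheme itself. Canonne, Guruswami, Meka and Sudan~\cite{CGMS15} showed an exponential price for imperfect randomness in classical one-way communication.

\paragraph{Many players.}
Le~Gall, Nadler, Nishimura and Oshman~\cite{LNNO24} showed that quantum messages do replace public coins in multiparty protocols built from modified equality queries. Montealegre, Rapaport and Valenzuela~\cite{MRV26} study the limits of such replacements, and raise the question of total Boolean functions in the multiparty setting. Section~\ref{sec:many} gives a separating total function when the number of players is large. Its use of the chain rule resembles information-theoretic proofs of de~Finetti theorems~\cite{BH13}.

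\paragraph{The opposite direction.}
Gavinsky~\cite{Gav19} gave a partial function for which quantum messages without shared resources are exponentially shorter than classical messages with a public coin. Together with our result, this makes the two models incomparable already for two-player partial functions.

\section{Model and Definitions}\label{sec:model}

There are $k\ge2$ players and a referee. In a \emph{quantum protocol}, each player sends a state of $b$ qubits that depends only on its own input. States may be mixed, which accounts for private coins. The referee measures the tensor product of the messages and outputs a bit. The output must be correct with probability at least $2/3$ on every input on which the function $f$ is defined. We write $\Q(f)$ for the least possible $b$. We write $\Rpub(f)$ for the corresponding message length when messages are classical and the players share a random string. Logarithms are in base $2$.

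\begin{definition}[\textbf{Zero Sum}]
In $\ZeroSum_{k,n}$, player $j$ holds $x_j\in\F_2^n$. The value is $1$ if $x_1+\dots+x_k=0$, and $0$ otherwise.
\end{definition}

\begin{definition}[\textbf{Gap Inner Product}]
In $\GapIP_{n,m}$, Alice holds $x\in(\F_2^m)^n$ and Bob holds $y\in(\F_2^m)^n$. The value is $z\in\{0,1\}$ if $\ip{x_i}{y_i}=z$ for at least $2n/3$ coordinates $i$. If this holds for neither $z$, the value is undefined.
\end{definition}

We have $\Rpub(\ZeroSum_{k,n})\le2$: each player sends its inner products with two shared random vectors, and the referee adds the answers. We also have $\Rpub(\GapIP_{n,m})\le m$: the players send $x_i$ and $y_i$ for a shared random $i$. Every input of one player forms a legal pair with the all-zero input of the other, so a protocol for $\GapIP_{n,m}$ assigns a message to every $x$ and every $y$.

We write $H$, $I$ and $D$ for the von Neumann entropy, mutual information and relative entropy. We freely use the chain rule, data processing and strong subadditivity, as well as the following standard facts~\cite{Wat18}.
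\begin{enumerate}
\item[(F1)] If a measurement accepts $\rho$ with probability at least $2/3$ and $\sigma$ with probability at most $1/3$, then $\|\rho-\sigma\|_1\ge2/3$. A partial trace does not increase the trace norm.
\item[(F2)] We have $\|\rho-\sigma\|_1\le2\sqrt{1-F(\rho,\sigma)^2}$, with equality for pure states. Fidelity is multiplicative under tensor products.
\item[(F3)] If $X$ is classical and the register $M$ is in state $\rho_x$ when $X=x$, then $I(X;M)=\E_xD(\rho_x\|\bar\rho)$, where $\bar\rho=\E_x\rho_x$.
\item[(F4)] We have $D(\rho\|\sigma)\ge-\log F(\rho,\sigma)^2\ge1-F(\rho,\sigma)^2$; see~\cite{MDSFT13} for the first inequality.
\end{enumerate}

In both proofs, the length of a message enters through the following standard lemma.

\begin{lemma}\label{lem:budget}
Let $(X_1,Y_1),\dots,(X_\ell,Y_\ell)$ be mutually independent pairs, where $X_j$ is classical and $Y_j$ is a possibly empty register. Write $X=(X_1,\dots,X_\ell)$ and $Y=(Y_1,\dots,Y_\ell)$. Let $M$ be a register that is in a product state with $Y$ for every value of $X$. Then
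\[
\sum_{j=1}^\ell I(X_j;M\mid Y)\le I(X;M\mid Y)\le H(M).
\]
In particular, the sum is at most $b$ if $M$ consists of $b$ qubits.
\end{lemma}
\begin{proof}
By independence, $I(X_j;X_{<j}\mid Y)=0$. Hence
\[
I(X_j;M\mid Y)\le I(X_j;MX_{<j}\mid Y)=I(X_j;M\mid YX_{<j}),
\]
and the chain rule gives the first inequality. For the second, we have $H(M\mid Y)\le H(M)$ and $H(M\mid XY)=H(M\mid X)\ge0$.
\end{proof}

\section{A Lower Bound for a Total Function of Many Players}\label{sec:many}

We begin with the simpler of the two bounds, in which a single pair of views fools the referee. Section~\ref{sec:two} does not depend on it.

\begin{theorem}\label{thm:many}
For all $k\ge2$ and $n\ge4$, we have $\Q(\ZeroSum_{k,n})\ge\min\{k,n\}/124$.
\end{theorem}

For $k\ge n$ this is tight up to the constant, since a player can send its whole input.

Fix a protocol with $b$-qubit messages. For a player $j$ and a vector $s\in\F_2^n$, let $\rho^j_s$ be the joint state of the messages of all \emph{other} players, when their inputs are uniform subject to having sum $s$.

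\begin{definition}
Two distinct vectors $s,s'\in\F_2^n$ form a \emph{$j$-fooling pair} if $F(\rho^j_s,\rho^j_{s'})>\sqrt{8/9}$.
\end{definition}

\begin{observation}\label{ob:nopair}
A correct protocol has no $j$-fooling pair, for any $j$.
\end{observation}

Indeed, give player $j$ the input $s$. The function is $1$ if the other inputs sum to $s$, and $0$ if they sum to $s'$. For a fooling pair, (F2) shows that the referee's states in these two cases differ by less than $2/3$ in trace norm. This contradicts (F1).

In the absence of fooling pairs, $O(n)$ copies of $\rho^j_s$ determine $s$. We show that, for a suitable $j$, so many copies carry too little information.

\begin{lemma}[\textbf{Copies reveal little}]\label{lem:copies}
There is a player $j$ with the following property. Let $S$ be uniform in $\F_2^n$, and let $Z_1\cdots Z_t$ be in the state $(\rho^j_s)^{\otimes t}$ when $S=s$. Then, for every $t\ge1$,
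\[
I(S;Z_1\cdots Z_t)\le b+\frac{tb}{k-1}.
\]
\end{lemma}
\begin{proof}
Give the first $k-1$ players independent uniform inputs $X_1,\dots,X_{k-1}$, and give the last player their sum. Let $Y=(Y_1,\dots,Y_{k-1})$ be the messages of the former, and $M$ the message of the latter. By Lemma~\ref{lem:budget}, some $j\le k-1$ satisfies $I(X_j;M\mid Y)\le b/(k-1)$.

Put $S=X_j$, and let $Z$ consist of $M$ and all $Y_i$ with $i\ne j$. Given $S=s$, the register $Z$ is in the state $\rho^j_s$ and is in a product state with $Y_j$. The messages $Y_i$ with $i\neq j$ are jointly independent of $(S,Y_j)$, so
\[
I(S;Z\mid Y_j)=I(X_j;M\mid Y)\le\frac b{k-1}.
\]
Now take $Y_j,Z_1,\dots,Z_t$ to be in a product state given $S$. For every $i$,
\[
I(S;Z_i\mid Y_jZ_{<i})=H(Z_i\mid Y_jZ_{<i})-H(Z_i\mid S)\le H(Z_i\mid Y_j)-H(Z_i\mid S)=I(S;Z\mid Y_j).
\]
Since $I(S;Y_j)\le b$, the chain rule gives $I(S;Y_jZ_1\cdots Z_t)\le b+tb/(k-1)$.
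\end{proof}

\begin{proofof}{Theorem~\ref{thm:many}}
We use a bound of Barnum and Knill~\cite{BaK02}; see also~\cite{HW12}. It says that a uniformly chosen one of $K$ states, whose pairwise fidelities are at most $\gamma$, can be identified with error probability at most $K\gamma$.

Take $j$ from Lemma~\ref{lem:copies} and set $t=12(n+1)$. By Observation~\ref{ob:nopair} and (F2), the $2^n$ states $(\rho^j_s)^{\otimes t}$ have pairwise fidelities at most $(8/9)^{6(n+1)}\le2^{-(n+1)}$. So $S$ can be recovered from $Z_1\cdots Z_t$ with error probability at most $1/2$. By Fano's inequality and Lemma~\ref{lem:copies},
\[
\frac n4\le\frac n2-1\le I(S;Z_1\cdots Z_t)\le b\left(1+\frac{12(n+1)}{k-1}\right)\le b\left(1+\frac{30n}k\right).
\]
Hence $b\ge(4/n+120/k)^{-1}\ge\min\{k,n\}/124$.
\end{proofof}

\section{A Lower Bound for a Boolean Function of Two Players}\label{sec:two}

This section proves our main theorem.

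\begin{theorem}\label{thm:main}
For all $n\ge1$ and $m\ge2$,
\[
\Q(\GapIP_{n,m})\ge\frac1{432}\min\left\{2^{m/2},\sqrt n\right\}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For $m=\lceil\log n\rceil$, we have $\Rpub(\GapIP_{n,m})\le\lceil\log n\rceil$ and $\Q(\GapIP_{n,m})=\Omega(\sqrt n)$. In particular, $c$-bit public-coin protocols for Boolean functions on $N$-bit inputs cannot in general be simulated with $2^{o(c)}N^{o(1)}$ qubits.
\end{corollary}

No two-player function has a much larger gap. By Newman's theorem~\cite{New91}, a $c$-bit public-coin protocol on $N$-bit inputs needs only $O(N)$ different random strings, after a constant number of repetitions. Arrange these strings in a square grid, as in~\cite{Amb96}. Alice sends her messages for a random row and Bob sends his for a random column, and the referee uses the string at the crossing. This takes $O(c\sqrt N)$ bits and only private coins. The ratio in Corollary~\ref{cor:main} is $\Omega(\sqrt N/\log^{3/2}N)$.

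We now describe the hard inputs. Alice's strings come from $\Sigma_A$ and Bob's from $\Sigma_B$, where
\[
\Sigma_A=\{(w,p,1): w\in\F_2^{m-2},\ p\in\F_2\},\qquad
\Sigma_B=\{(w',1,q): w'\in\F_2^{m-2},\ q\in\F_2\}.
\]
Throughout, $\E_u$ and $\E_v$ denote independent uniform averages over $u\in\Sigma_A$ and $v\in\Sigma_B$. Set
\[
h(u,v)=(-1)^{\ip uv}=(-1)^{\ip w{w'}+p+q},\qquad\lambda=2^{1-m/2}\le1.
\]

\begin{observation}\label{ob:spectral}
For every $v$ we have $\E_uh(u,v)=0$. For every function $f$ from $\Sigma_A$ to a finite-dimensional Hilbert space,
\[
\E_v\Bigl\|\E_uh(u,v)f(u)\Bigr\|^2\le\lambda^2\E_u\|f(u)\|^2 .
\]
Both statements also hold with the roles of $u$ and $v$ exchanged.
\end{observation}
\begin{proof}
The first statement follows by averaging over $p$. For the second, let $g(w)=\E_p(-1)^pf(w,p,1)$ and $\hat g(w')=\E_w(-1)^{\ip w{w'}}g(w)$. Then $\E_uh(u,v)f(u)=(-1)^q\hat g(w')$. By Parseval's identity, $\E_{w'}\|\hat g(w')\|^2=2^{-(m-2)}\E_w\|g(w)\|^2$, which is at most $\lambda^2\E_u\|f(u)\|^2$.
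\end{proof}

For $z\in\{0,1\}$, let $\mu_z$ be the uniform distribution on pairs $(u,v)\in\Sigma_A\times\Sigma_B$ with $\ip uv=z$. Its density with respect to the uniform distribution is $1+(-1)^zh(u,v)$, and both its marginals are uniform.

For $R\subseteq[n]$, let $\mathcal D^z_R$ be the following distribution on inputs. The pairs $(x_i,y_i)$ are independent. Each is drawn from $\mu_z$ if $i\in R$, and uniformly from $\Sigma_A\times\Sigma_B$ otherwise. We call the coordinates in $R$ \emph{planted}. Fix a protocol with $b$-qubit messages $\rho_x$ and $\sigma_y$, and denote the referee's view by
\[
\Omega^z_R=\E_{(x,y)\sim\mathcal D^z_R}\rho_x\otimes\sigma_y .
\]
When $R$ is empty, this view does not depend on $z$. When $|R|\ge2n/3$, the function equals $z$ on the entire support of $\mathcal D^z_R$. We will grow $R$ from one extreme to the other while keeping the view nearly fixed.

Section~\ref{sec:fooling} finds the next coordinate to plant. Section~\ref{sec:product} bounds the effect of planting it when the earlier coordinates are fixed. Section~\ref{sec:hybrid} averages over the earlier coordinates and completes the proof.

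\subsection{Fooling coordinates}\label{sec:fooling}

Let $R\subseteq[n]$ and $i\notin R$. For $a\in\Sigma_A^R$ and $u\in\Sigma_A$, let $\rho_{a,u}$ be the average of $\rho_x$ over all $x\in\Sigma_A^n$ with $x_R=a$ and $x_i=u$. Let $\rho_a=\E_u\rho_{a,u}$. Define $\sigma_{a',v}$ and $\sigma_{a'}$ in the same way for Bob.

\begin{definition}\label{def:fooling}
The \emph{leaks} of Alice and Bob at coordinate $i$ are
\[
\alpha_{R,i}(a)=\E_u\bigl[1-F(\rho_{a,u},\rho_a)^2\bigr],\qquad
\beta_{R,i}(a')=\E_v\bigl[1-F(\sigma_{a',v},\sigma_{a'})^2\bigr].
\]
Let $\bar\alpha_{R,i}$ and $\bar\beta_{R,i}$ be their averages over uniform $a\in\Sigma_A^R$ and $a'\in\Sigma_B^R$. We call $i$ an \emph{$(R,\varepsilon)$-fooling coordinate} if $\bar\alpha_{R,i}+\bar\beta_{R,i}\le2\varepsilon$.
\end{definition}

Leaks lie in $[0,1]$, and they do not depend on $z$.

\begin{lemma}[\textbf{A coordinate that fools both players}]\label{lem:fooling}
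If $|R|<2n/3$, then there is an $(R,3b/n)$-fooling coordinate $i\notin R$.
\end{lemma}
\begin{proof}
Fix $a$. Let Alice's input $X$ be uniform in $\Sigma_A^n$ subject to $X_R=a$, and let $M$ be her message. By (F3) and (F4),
\[
\alpha_{R,i}(a)\le\E_uD(\rho_{a,u}\|\rho_a)=I(X_i;M).
\]
The variables $X_i$ with $i\notin R$ are independent. Lemma~\ref{lem:budget}, with empty registers $Y_j$, therefore gives $\sum_{i\notin R}\alpha_{R,i}(a)\le b$. Averaging over $a$ and doing the same for Bob, we get
\[
\sum_{i\notin R}\bigl(\bar\alpha_{R,i}+\bar\beta_{R,i}\bigr)\le2b.
\]
The sum has more than $n/3$ terms, so one of them is at most $6b/n$.
\end{proof}

\subsection{Two leaks multiply}\label{sec:product}

The next lemma concerns a single coordinate. Its bound does not depend on the dimension of the states.

\begin{lemma}[\textbf{Leaks multiply}]\label{lem:product}
Let $(\rho_u)_{u\in\Sigma_A}$ and $(\sigma_v)_{v\in\Sigma_B}$ be families of states, with averages $\bar\rho$ and $\bar\sigma$. Let $\alpha=\E_u[1-F(\rho_u,\bar\rho)^2]$ and $\beta=\E_v[1-F(\sigma_v,\bar\sigma)^2]$. Then
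\[
\Bigl\|\E_{u,v}h(u,v)\,\rho_u\otimes\sigma_v\Bigr\|_1\le8\lambda\sqrt{\alpha\beta}+4\alpha\beta .
\]
\end{lemma}
\begin{proof}
Fix a purification $\ket\psi$ of $\bar\rho$. By Theorem~\ref{thm:uhlmann}, each $\rho_u$ has a purification
\[
\ket{\psi_u}=c_u\ket\psi+\ket{\xi_u},\qquad c_u=F(\rho_u,\bar\rho)\in[0,1],\qquad\langle\psi|\xi_u\rangle=0 .
\]
Here $\|\xi_u\|^2=1-c_u^2$, so $\E_u\|\xi_u\|^2=\alpha$. Write $\ketbra{\psi_u}{\psi_u}=P+L_u+K_u$, where
\[
P=\ketbra\psi\psi,\qquad
L_u=c_u\bigl(\ketbra{\xi_u}\psi+\ketbra\psi{\xi_u}\bigr),\qquad
K_u=\ketbra{\xi_u}{\xi_u}-\|\xi_u\|^2P .
\]
Do the same for Bob, obtaining vectors $\xi'_v$ with $\E_v\|\xi'_v\|^2=\beta$ and operators $P',L'_v,K'_v$. We record that
\begin{equation}\label{eq:norms}
\|K_u\|_1=2\|\xi_u\|^2\le2\|\xi_u\|,\qquad
\|K'_v\|_1=2\|\xi'_v\|^2,\qquad
\|L'_v+K'_v\|_1=2\|\xi'_v\|.
\end{equation}
The last equality is (F2), since $L'_v+K'_v$ is the difference of two pure states.

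By (F1), it suffices to bound the trace norm with the purifications in place of $\rho_u$ and $\sigma_v$. Every term containing $P$ or $P'$ vanishes, because $h$ averages to zero in each argument. What remains is
\begin{equation}\label{eq:three}
\E_{u,v}h(u,v)\,L_u\otimes(L'_v+K'_v)
\;+\;\E_{u,v}h(u,v)\,K_u\otimes L'_v
\;+\;\E_{u,v}h(u,v)\,K_u\otimes K'_v .
\end{equation}

To treat the first two terms, let $\ket{\eta_v}=\E_uh(u,v)c_u\ket{\xi_u}$. Since $h$ is real,
\[
\E_uh(u,v)L_u=\ketbra{\eta_v}\psi+\ketbra\psi{\eta_v},
\]
and this operator has trace norm at most $2\|\eta_v\|$. By Observation~\ref{ob:spectral}, $\E_v\|\eta_v\|^2\le\lambda^2\alpha$. Thus, for arbitrary operators $\Gamma_v$, the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:linear}
\Bigl\|\E_{u,v}h(u,v)\,L_u\otimes\Gamma_v\Bigr\|_1
\le\E_v\bigl[2\|\eta_v\|\,\|\Gamma_v\|_1\bigr]
\le2\lambda\sqrt\alpha\,\Bigl(\E_v\|\Gamma_v\|_1^2\Bigr)^{1/2}.
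\end{equation}
Take $\Gamma_v=L'_v+K'_v$. By~\eqref{eq:norms}, the first term of~\eqref{eq:three} has trace norm at most $4\lambda\sqrt{\alpha\beta}$. For the second term, apply~\eqref{eq:linear} with the players exchanged. Since $\E_u\|K_u\|_1^2\le4\alpha$, we again get $4\lambda\sqrt{\alpha\beta}$. Finally, $|h|=1$, so the third term has trace norm at most $\E_u\|K_u\|_1\cdot\E_v\|K'_v\|_1=4\alpha\beta$.
\end{proof}

\subsection{From one coordinate to many}\label{sec:hybrid}

Alice's leak depends on her planted strings, and Bob's leak depends on his. These strings are correlated, so we must rule out that the two leaks tend to be large together. The following is a special case of Witsenhausen's tensorization of maximal correlation~\cite{Wit75}. We include the short proof.

\begin{lemma}[\textbf{Planted coordinates are a poor public coin}]\label{lem:correlation}
Let $f:\Sigma_A^R\to[0,1]$ and $g:\Sigma_B^R\to[0,1]$ have averages $\bar f$ and $\bar g$ under the uniform distributions. For $z\in\{0,1\}$,
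\[
\E_{(a,a')\sim\mu_z^R}f(a)g(a')\le\bar f\bar g+\lambda\sqrt{\bar f\bar g}.
\]
\end{lemma}
\begin{proof}
All norms and inner products in this proof are those of $L^2$ under the uniform distributions. Define $T:L^2(\Sigma_A)\to L^2(\Sigma_B)$ by
\[
(T\varphi)(v)=\E_u\bigl(1+(-1)^zh(u,v)\bigr)\varphi(u).
\]
By Observation~\ref{ob:spectral}, $T$ preserves constants. It also maps functions of mean zero to functions of mean zero, multiplying their norms by at most $\lambda$.

Decompose $f=\sum_{S\subseteq R}f_S$ orthogonally, where $f_S$ lies in the tensor product of the mean-zero functions at the coordinates in $S$ and the constants at the other coordinates. Decompose $g$ likewise. The operator $T^{\otimes R}$ respects these decompositions and has norm at most $\lambda^{|S|}$ on the part indexed by $S$. Therefore the expectation in the lemma equals
\[
\ip{T^{\otimes R}f}g\le\bar f\bar g+\lambda\sum_{S\ne\emptyset}\|f_S\|\|g_S\|\le\bar f\bar g+\lambda\|f\|\|g\|.
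\]
As the values lie in $[0,1]$, we have $\|f\|^2\le\bar f$ and $\|g\|^2\le\bar g$.
\end{proof}

\begin{lemma}[\textbf{The price of one step}]\label{lem:step}
Let $i\notin R$, and write $\bar\alpha=\bar\alpha_{R,i}$ and $\bar\beta=\bar\beta_{R,i}$. For $z\in\{0,1\}$,
\[
\bigl\|\Omega^z_{R\cup\{i\}}-\Omega^z_R\bigr\|_1\le12\lambda\sqrt{\bar\alpha\bar\beta}+4\bar\alpha\bar\beta .
\]
In particular, if $i$ is $(R,\varepsilon)$-fooling, this is at most $12\lambda\varepsilon+4\varepsilon^2$.
\end{lemma}
\begin{proof}
The density of $\mathcal D^z_{R\cup\{i\}}$ with respect to $\mathcal D^z_R$ is $1+(-1)^zh(x_i,y_i)$. In both distributions, the strings of $x$ and $y$ outside $R\cup\{i\}$ are uniform and independent of everything else. Hence
\[
\Omega^z_{R\cup\{i\}}-\Omega^z_R=(-1)^z\E_{(a,a')\sim\mu_z^R}\ \E_{u,v}h(u,v)\,\rho_{a,u}\otimes\sigma_{a',v}.
\]
We apply the triangle inequality to the outer average, and Lemma~\ref{lem:product} to each $(a,a')$. This bounds the trace norm by
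\[
\E_{(a,a')\sim\mu_z^R}\Bigl[8\lambda\sqrt{\alpha_{R,i}(a)\,\beta_{R,i}(a')}+4\,\alpha_{R,i}(a)\,\beta_{R,i}(a')\Bigr].
\]
The marginals of $a$ and $a'$ are uniform. By Cauchy--Schwarz, the first summand contributes at most $8\lambda\sqrt{\bar\alpha\bar\beta}$. By Lemma~\ref{lem:correlation}, the second contributes at most $4\bar\alpha\bar\beta+4\lambda\sqrt{\bar\alpha\bar\beta}$. The last claim follows from $\sqrt{\bar\alpha\bar\beta}\le(\bar\alpha+\bar\beta)/2\le\varepsilon$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
Let $\varepsilon=3b/n$. Start with $R=\emptyset$. As long as $|R|<2n/3$, add to $R$ an $(R,\varepsilon)$-fooling coordinate, which exists by Lemma~\ref{lem:fooling}. After at most $n$ steps we reach a set $R^*$ with $|R^*|\ge2n/3$. By Lemma~\ref{lem:step}, for both values of $z$,
\[
\bigl\|\Omega^z_{R^*}-\Omega^z_\emptyset\bigr\|_1\le n\bigl(12\lambda\varepsilon+4\varepsilon^2\bigr)=36\left(\lambda b+\frac{b^2}n\right).
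\]
Every input in the support of $\mathcal D^z_{R^*}$ has value $z$. So the referee outputs $z$ on $\Omega^z_{R^*}$ with probability at least $2/3$. Using (F1) and $\Omega^0_\emptyset=\Omega^1_\emptyset$, we obtain
\[
\frac23\le\bigl\|\Omega^0_{R^*}-\Omega^1_{R^*}\bigr\|_1\le72\left(\lambda b+\frac{b^2}n\right).
\]
Thus $\lambda b\ge1/216$ or $b^2/n\ge1/216$. In the first case $b\ge2^{m/2}/432$, and in the second $b\ge\sqrt n/15$.
\end{proofof}

\section{Discussion and Open Questions}\label{sec:discussion}

Our two-player function is partial, and the proof depends on this. The promise lets us leave a third of the coordinates unplanted, which is what keeps fooling coordinates available until the end. We do not obtain a separation for a total function of two players. A natural candidate is incidence between a point and a line with $N$-bit integer coordinates, which public-coin players can test modulo a random prime of $O(\log N)$ bits.

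\begin{oq}
Is there a total two-player Boolean function $f$ on $N$-bit inputs with $\Rpub(f)=\log^{O(1)}N$ and $\Q(f)=N^{\Omega(1)}$?
\end{oq}

Theorem~\ref{thm:many} does concern a total function, but it is polynomial in $n$ only when $k$ is. For $k=2$ the function is equality and is easy. We expect a third player to make it hard.

\begin{oq}
Is $\Q(\ZeroSum_{3,n})=n^{\Omega(1)}$?
\end{oq}

Finally, Theorem~\ref{thm:main} shows that a general simulation of $c$-bit public-coin messages needs $\Omega(2^{c/2})$ qubits when inputs are long enough. The known simulations~\cite{Yao03,GS05,GKW06} have a larger constant in the exponent.

\begin{oq}
What is the infimum of all $\kappa$ such that $\Q(f)\le2^{\kappa\Rpub(f)}\log^{O(1)}N$ for every two-player Boolean function $f$ on $N$-bit inputs?
\end{oq}

\appendix

\section{Noisy Shared Randomness and Entanglement with the Referee}\label{app:noisy}

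We show that the separation persists when the quantum players receive considerable help.

\begin{definition}
Let $0\le\tau<1$. In a \emph{$\tau$-assisted protocol}, Alice receives $r\in\{0,1\}^\ell$ and Bob receives $r'\in\{0,1\}^\ell$, for an arbitrary $\ell$. The pairs $(r_j,r'_j)$ are independent, and each consists of two uniform bits that agree with probability $(1+\tau)/2$. The referee sees both strings. In addition, the referee shares an arbitrary finite-dimensional state with Alice and another with Bob. These two states are independent of each other, of the strings, and of the inputs.
\end{definition}

\begin{theorem}\label{thm:noisy}
For all $n\ge1$ and $m\ge2$, every $\tau$-assisted protocol for $\GapIP_{n,m}$ with $b$-qubit messages satisfies
\[
b\ge\frac1{864}\min\left\{2^{m/2},n^{(1-\tau)/2}\right\}.
\]
\end{theorem}

We use the two-function hypercontractive inequality~\cite{OD14}. It states that $\E f(r)g(r')\le\|f\|_{1+\tau}\|g\|_{1+\tau}$ for all real functions $f$ and $g$ on $\{0,1\}^\ell$. For functions with values in $[0,1]$, it implies
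\begin{equation}\label{eq:hyper}
\E f(r)g(r')\le\bigl(\E f\cdot\E g\bigr)^{1/(1+\tau)}.
\end{equation}

\begin{proofof}{Theorem~\ref{thm:noisy}}
Fix $r$ and $r'$. Let $M$ be Alice's message, and let $E$ be the referee's part of the state shared with her. We regard the joint state of $ME$ as $\rho_x$, and define $\sigma_y$ similarly. The referee then holds $\rho_x\otimes\sigma_y$. Lemma~\ref{lem:step} applies to these states, as its proof uses no bound on their dimension. Write $\Omega^z_R(r,r')$, $\bar\alpha_{R,i}(r)$ and $\bar\beta_{R,i}(r')$ for the resulting views and average leaks.

The state of $E$ alone does not depend on Alice's input $X$. So, for any distribution of $X$, we have $I(X;ME)=I(X;M\mid E)\le2b$. Using this with the first inequality of Lemma~\ref{lem:budget}, the proof of Lemma~\ref{lem:fooling} gives $\sum_{i\notin R}\bar\alpha_{R,i}(r)\le2b$ for every $r$, and likewise for Bob. Hence, whenever $|R|<2n/3$, some $i\notin R$ satisfies
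\[
\E_r\bar\alpha_{R,i}(r)+\E_{r'}\bar\beta_{R,i}(r')\le2\varepsilon,\qquad\text{where }\varepsilon=6b/n .
\]
This choice of $i$ does not depend on the values of $r$ and $r'$. Average Lemma~\ref{lem:step} over the two strings, using Cauchy--Schwarz for its first term and~\eqref{eq:hyper} for its second. We get
\[
\E_{r,r'}\bigl\|\Omega^z_{R\cup\{i\}}(r,r')-\Omega^z_R(r,r')\bigr\|_1\le12\lambda\varepsilon+4\varepsilon^{2/(1+\tau)}.
\]
Grow $R$ to $R^*$ as in the proof of Theorem~\ref{thm:main}. The referee's full state is block diagonal in $(r,r')$, so (F1) gives
\[
\frac23\le\E_{r,r'}\bigl\|\Omega^0_{R^*}(r,r')-\Omega^1_{R^*}(r,r')\bigr\|_1\le144\lambda b+8n\left(\frac{6b}n\right)^{2/(1+\tau)}.
\]
One of the two terms on the right is at least $1/3$. If it is the first, then $b\ge2^{m/2}/864$. If it is the second, then $b\ge\frac n6(24n)^{-(1+\tau)/2}\ge n^{(1-\tau)/2}/144$.
\end{proofof}

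\end{document}
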